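# The unitary cohomology of the Higman–Thompson groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the reduced cohomology of Thompson's group $V$, and of all the Higman–Thompson groups $V_{n,r}$, in every degree and with coefficients in every unitary representation. A representation has non-zero reduced cohomology if and only if some rigid stabilizer fixes a non-zero vector. The irreducible representations with reduced cohomology in degree one alone are exactly those that extend to the Cuntz algebra. We also compute the unitary cohomology of the $d$-dimensional Brin–Thompson groups, which is concentrated in the degrees divisible by $d$. The proof combines a homological stability theorem for arbitrary unitary coefficients with a computation of the stable cohomology.

## Introduction

Brown [Br2] proved that Thompson's group $V$ is rationally acyclic. Szymik and Wahl [SW] proved that it is integrally acyclic, by identifying the homology of the Higman–Thompson group $V_{n,r}$ with that of a component of the infinite loop space of the mod $n-1$ Moore spectrum. Li [Li] extended their computation to topological full groups.

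The picture changes when the coefficients are a unitary representation. The cohomology of $V$ with coefficients in $\ell^2(V)$ still vanishes [ST], but Farley [Fa] constructed a proper 1-cocycle in another representation. Which unitary representations have cohomology, and what is it? For semisimple groups this was answered by Vogan and Zuckerman [VZ] in the real case and by Casselman in the $p$-adic case (see [BW]). The group $V$ is not of type I, so one cannot proceed by listing its representations, and its rational cohomological dimension is infinite. In this paper we show that the question nevertheless has a short answer.

The group $V_{n,r}$ acts on the Cantor set $X$ of ends of a forest of $r$ rooted $n$-ary trees. Let $M$ be a unitary representation, and choose $k$ disjoint cylinders that do not cover $X$. Let $M_k\subset M$ be the space of vectors fixed by every group element that is the identity on these cylinders. The symmetric group $\Sigma_k$ acts on $M_k$ by permuting the cylinders. Choose $g_{a,b}\in V_{n,r}$ that maps the $a$-th cylinder canonically onto the $b$-th of its $n$ subcylinders and is the identity on the other $k-1$ cylinders. Then
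$$T_a=g_{a,1}+\dots+g_{a,n}$$
defines an operator on $M_k$ that is independent of the choices. We write $\overline H^*$ for reduced cohomology, that is, cocycles modulo the closure of the coboundaries.

**Theorem 1.** *For all $n\ge2$, $r\ge1$, $k\ge0$ and every unitary representation $M$ of $V_{n,r}$, there is a natural isomorphism*
$$\overline H^k(V_{n,r};M)\ \cong\ M_k\big/\big\langle\, v-T_av,\ \ \sigma v-\operatorname{sgn}(\sigma)v\,\big\rangle .$$
*Here $v\in M_k$, $1\le a\le k$ and $\sigma\in\Sigma_k$, and the linear span on the right is closed.*

For trivial coefficients, $1-T_a$ is multiplication by $1-n$, the map whose cofibre is the Moore spectrum of [SW].

The *rigid stabilizer* of a non-empty clopen set $W\subset X$ is the subgroup of elements supported in $W$. Theorem 1 gives the following description of the cohomological representations.

**Corollary 2** (Theorems 5.1 and 5.3). *Let $M$ be a non-trivial irreducible unitary representation of $V_{n,r}$. There is an $\ell\in\{0,1,\dots,\infty\}$ such that $\overline H^k(V_{n,r};M)\neq0$ exactly for $1\le k\le\ell$. Moreover:*

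1. *$\ell\geq1$ if and only if some rigid stabilizer fixes a non-zero vector.*
2. *$\ell=1$ if and only if $M$ extends to the algebra of $r\times r$ matrices over the Cuntz algebra $\mathcal O_n$.*
3. *$1\le\ell<\infty$ if and only if $M$ lives on finite configurations in $X$, in the sense of Definition 5.2. In that case $\ell$ is the number of points.*

In degree one, the theorem says that Farley's cocycle is universal.

**Corollary 3** (Theorem 5.5). *Every 1-cocycle of $V_{n,r}$ in a unitary representation is the sum of a limit of coboundaries and an equivariant linear image of Farley's cocycle.*

We do not describe the closure of zero in the ordinary cohomology of $V_{n,r}$, but we can decide when the ordinary cohomology vanishes altogether.

**Corollary 4** (Theorem 5.6). *For a unitary representation $M$ the following are equivalent: $H^q(V_{n,r};M)=0$ for all $q$; the same holds for $q\le2$; the rigid stabilizers have no almost invariant vectors in $M$.*

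The proof applies to the higher-dimensional groups $dV_{n,r}$, which include Brin's groups $dV=dV_{2,1}$ [Bri]. Cylinders become $d$-dimensional boxes, and there is an operator $T_{i,a}$ for each direction $i$ in which the $a$-th box can be cut. Theorem 1 is the case $d=1$ of the following result.

**Theorem 5.** *Let $M$ be a unitary representation of $dV_{n,r}$. Then $\overline H^q(dV_{n,r};M)=0$ unless $d$ divides $q$, and*
$$\overline H^{dk}(dV_{n,r};M)\ \cong\ M_k\big/\big\langle\, v-T_{i,a}v,\ \ \sigma v-\operatorname{sgn}(\sigma)^d v\,\big\rangle ,$$
*where the span is closed. If $d\ge2$, ordinary and reduced cohomology agree.*

For $d\geq 2$, the vanishing in degree one is property (T), which Fournier-Facio, Sauer and Schesler [FSS] proved for $dV$ with $d$ sufficiently large. The vanishing below degree $d$ is a higher Kazhdan property in the sense of Bader and Sauer [BS]. Neither is an input to our proof, which has to work for $V$, where both fail.

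As in [SW], we first prove stability and then compute the stable cohomology. Stability theorems with twisted coefficients usually assume that the coefficients have finite degree. We replace this assumption by an estimate: the translates of an alternating class under disjoint embeddings are orthogonal, so their average is small. It follows that restriction to a rigid stabilizer is split injective, with a continuous splitting. The continuity lets us pass to reduced cohomology, where spectral sequences are not available.

We then identify the stable classes with the cohomology of a category of embeddings. To compute it, we filter the space of closed subsets of the Cantor set by cardinality. The subsets with $k$ points contribute a Koszul complex whose cohomology is concentrated in degree $dk$.

Several ideas are borrowed. Extending representations to partial bijections is Olshanski's method for the infinite symmetric group [Ol]. Commuting subgroups are used to localize reduced classes as in Shalom's work [Sh]. The passage from a group to a category of embeddings follows Segal [Se] and, for twisted coefficients, Djament and Vespa [DV]. The space of closed subsets is the unit space of Paterson's universal groupoid [Pa], and the Koszul complexes extend Matui's computation for shifts of finite type [Ma].

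Section 1 introduces the groups and the functor associated with a representation. Section 2 proves stability. Section 3 passes to the category of embeddings, and Section 4 computes its cohomology and proves the formula in Theorem 5. Section 5 contains the consequences, including the last assertion of Theorem 5. Throughout, the integers $n\ge2$, $r\ge1$ and $d\ge1$ are fixed, and $[k]=\{1,\dots,k\}$.

## 1. Cantor cubes and representations

In this section we recall the groups and organize the vectors fixed by rigid stabilizers into a functor.

### 1.1 Embeddings

Let $C=([n]^{\mathbb N})^d$. For $i\in[d]$ and $b\in[n]$, let $s_{i,b}\colon C\to C$ prefix the letter $b$ to the $i$-th coordinate. A *parametrization* is a map $C\to C\times\mathbb N$ of the form $x\mapsto(s(x),j)$, where $s$ is a composite of maps $s_{i,b}$. Its image is a *box*.

An *object* is a compact open subset of $C\times\mathbb N$, or equivalently a finite disjoint union of boxes. An *embedding* $Y\to Y'$ of objects is an injection that, for some finite partition of $Y$ into boxes, carries their parametrizations to parametrizations. It is *proper* if it is not surjective, and $\mathrm{Emb}^\circ(Y,Y')$ is the set of proper embeddings. Objects and embeddings form a countable category $\mathbf{Emb}$. Let $\mathbf{Emb}_+$ be the full subcategory of non-empty objects.

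Let $G_Y$ be the automorphism group of $Y$. If $Y\subset Y'$, then $G_Y\subset G_{Y'}$, by extending by the identity. We put
$$X=C\times[r],\qquad G=G_X=dV_{n,r}.$$

The Bernoulli measure of an object lies in $\mathbb Z[1/n]$. Its residue modulo $n-1$ is the number of boxes in any partition. Cutting a box adds $n-1$ boxes, so two non-empty objects are isomorphic exactly when their residues agree. Applying this to complements gives:

**(E)** *If $Y'\neq\emptyset$, then $\mathrm{Emb}^\circ(Y,Y')$ is non-empty and $G_{Y'}$ acts transitively on it.*

We use two results from the literature. For every non-empty object $Y$:

**(F)** *The group $G_Y$ is of type $F_\infty$.* See [Br1] for $d=1$, [FMWZ] for $n=2$, and [MMN] in general.

**(A)** *$H_q(G_Y;\mathbb C)=0$ for all $q>0$.* See [Br2, SW] for $d=1$, and [Li] in general.

**Lemma 1.1.** *If $W\cap W'\ne\emptyset$, then $G_W$ and $G_{W'}$ generate $G_{W\cup W'}$.*

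*Proof.* Put $D=W\setminus W'$. The pointwise stabilizer of $D$ in $G_{W\cup W'}$ is $G_{W'}$. So it suffices to move any proper embedding $f\colon D\to W\cup W'$ to the inclusion using the two subgroups. After applying an element of $G_W$ if necessary, the image of $f$ misses a point of $W'$. By (E), an element of $G_{W'}$ then moves $f(D)\cap W'$ into a proper subset of $W\cap W'$. Now $f$ is a proper embedding into $W$, and (E) applies again. ∎

### 1.2 The functor of fixed vectors

Fix a unitary representation $M$ of $G$. For an object $W\subset X$, let $P_W$ be the orthogonal projection onto $M^{G_W}$.

**Lemma 1.2.** *If $W\cap W'\neq\emptyset$, then $P_WP_{W'}=P_{W\cup W'}$.*

*Proof.* Let $v$ be fixed by $G_{W'}$. We must show that $P_Wv$ is fixed by $G_{W\cup W'}$, and we may assume that $D=W\setminus W'$ is non-empty. For a proper embedding $f\colon D\to W$, put $fv=gv$, where $g\in G_W$ is any extension of $f$. By (E), the inner product $\langle fv,f'v\rangle$ takes one value $\kappa$ on all pairs whose images are disjoint and do not cover $W$.

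Choose a non-empty object $O\subsetneq W\cap W'$ and embeddings $f_1,f_2,\dots\colon D\to O$ whose images are disjoint and converge to a point $x$. The means $z_m=\frac1m\sum_{j\le m}f_jv$ satisfy
$$\|z_m-z_l\|^2=(\|v\|^2-\kappa)\,|1/m-1/l|.$$
They converge to a vector $z$ with $\|z\|^2=\kappa$, and $\langle fv,z\rangle=\kappa$ whenever $x\notin f(D)$. For $g\in G_W$, at most one of the sets $gf_j(D)$ contains $x$. Hence $\langle gz,z\rangle=\kappa$, and so $gz=z$. As $z$ lies in the closed convex hull of $G_Wv$, we have $z=P_Wv$.

Each $f_j$ extends to an element of $G_{D\cup O}$, which commutes with $G_{W'\setminus O}$. So $z$ is also fixed by $G_{W'\setminus O}$, and Lemma 1.1 finishes the proof. ∎

**Definition 1.3.** For an object $Y$, let
$$N(Y)=\operatorname{Hom}_G(\mathbb C[\mathrm{Emb}^\circ(Y,X)],M).$$
We write $fv\in M$ for the value of $v\in N(Y)$ at $f$.

If $Y\subsetneq X$, evaluation at the inclusion identifies $N(Y)$ with the Hilbert space $M^{G_{X\setminus Y}}$. In particular $N(\emptyset)=M^G$. An embedding $e\colon Y\to Y'$ induces an isometry $e\colon N(Y)\to N(Y')$, with adjoint $e^*$. For $U\subset Y$, let $Q_U$ be the orthogonal projection of $N(Y)$ onto $N(U)$. Lemma 1.2 gives
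$$Q_UQ_{U'}=Q_{U\cap U'}.\tag{1}$$

Let $\mathbf{Par}$ be the category of objects and *partial embeddings*, meaning embeddings defined on a subobject of the source. A partial embedding acts on $N$ by first projecting to its domain and then applying the embedding. By (1), this makes $N$ a functor on $\mathbf{Par}$. It sends inverses of partial embeddings to adjoints.

Put $Y_k=C\times[k]$ and $M_k=N(Y_k)$. Let $s^a_{i,b}$ be the self-embedding of $Y_k$ that is $s_{i,b}$ on the $a$-th copy of $C$ and the identity on the others. Define
$$T_{i,a}=\sum_{b\in[n]}s^a_{i,b},\qquad Q_a=Q_{C\times([k]\setminus\{a\})},\qquad M_k^\circ=\bigcap_{a\in[k]}\ker Q_a .$$

**Lemma 1.4.**

1. *The $Q_a$ commute with each other and with all the operators $s^{a'}_{i,b}$.*
2. *If $(i,a)\ne(i',a')$, then $s^a_{i,b}$ commutes with $s^{a'}_{i',b'}$ and with its adjoint.*
3. *On the image of $Q_a$ we have $T_{i,a}=n$.*
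4. *On $\ker Q_a$, the operators $s^a_{i,1},\dots,s^a_{i,n}$ are isometries with orthogonal ranges. In particular $T_{i,a}^*T_{i,a}=n$ there.*

*Proof.* These follow from identities in $\mathbf{Par}$. The commutation relations hold there, and $s^a_{i,b}Q_a=Q_a$. The composite $(s^a_{i,b})^{-1}s^a_{i,b'}$ is the identity if $b=b'$, and is $Q_a$ otherwise. ∎

### 1.3 Topologies

All our groups and categories are countable, and the modules that we resolve have countable dimension. Their Ext groups with coefficients in $M$ or $N$ are therefore computed by complexes of countable products of Hilbert spaces, which are Fréchet spaces. The resulting topology does not depend on the choice of a countable projective resolution. A bar denotes the quotient by the closure of zero.

**Lemma 1.5.** *If a continuous chain map $A^*\to B^*$ of complexes of Fréchet spaces is surjective on $H^q$, then it is open on $H^q$. In particular, if it is bijective on $H^q$, then it is an isomorphism on $\overline H^q$.*

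*Proof.* Apply the open mapping theorem to the surjection $Z^q(A)\oplus B^{q-1}\to Z^q(B)$. ∎

By (F), the cohomology of $G_Y$ with coefficients in $M$ is also computed by a complex of finite powers of $M$. Then $\overline H^q$ is the kernel of the Laplacian $\Delta_q=\delta\delta^*+\delta^*\delta$.

## 2. Homological stability

For an object $W\subsetneq X$, Shapiro's lemma and (E) give
$$H^q(G_{X\setminus W};M)=\operatorname{Ext}^q_G(\mathbb C[\mathrm{Emb}^\circ(W,X)],M).$$
The monoid of self-embeddings of $W$ therefore acts on this space from the left.

Explicitly, let $F_*$ be a resolution of $\mathbb C$ by finitely generated free $\mathbb C[G_{X\setminus W}]$-modules, and let $g\in G$ extend a self-embedding $e$ of $W$. Then $h\mapsto g^{-1}hg$ is an endomorphism of $G_{X\setminus W}$. If $\theta\colon F_*\to F_*$ is an augmentation-preserving chain map that is semilinear for this endomorphism, then $e$ is induced by the bounded chain map
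$$\tilde e(y)=g\circ y\circ\theta .\tag{2}$$
Elements of $G_W$ simply act on the coefficients.

In this section and the next, fix a box $D\subsetneq X$, identify it with $C$, and put
$$U=X\setminus D,\qquad \nu=\frac1n\sum_{b\in[n]}s_{1,b}.$$
Call a class in $H^q(G_U;M)$ or $\overline H^q(G_U;M)$ *stable* if all self-embeddings of $D$ fix it.

**Theorem 2.1.** *For all $q$, the restriction maps*
$$H^q(G;M)\to H^q(G_U;M)\qquad\text{and}\qquad \overline H^q(G;M)\to\overline H^q(G_U;M)$$
*are split injective, and their images consist of the stable classes.*

### 2.1 The complex of disjoint embeddings

For a non-empty object $Y$, let $\Omega(Y)$ be the simplicial complex with vertex set $\mathrm{Emb}^\circ(D,Y)$ in which finitely many vertices span a simplex if their images are disjoint and do not cover $Y$. It is a relative of the complex $\mathrm U_r^\infty$ of [SW].

**Lemma 2.2.** *The complex $\Omega(Y)$ is contractible.*

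*Proof.* These complexes are non-empty, and the link of a vertex $f$ is $\Omega(Y\setminus f(D))$. Assume that they are all $(k-1)$-connected. We show that the inclusion of a finite subcomplex $L\subset\Omega(Y)$ of dimension at most $k$ is null-homotopic.

Let $\varphi\colon L\to\Omega(Y)$ be simplicial and injective on each simplex. Let $x$ be a vertex and $f=\varphi(x)$. Changing the value at $x$ to a vertex $f'$ with $f'(D)\subset f(D)$ gives another such map $\varphi'$. By induction, the restriction of $\varphi$ to the link of $x$ extends to a map from the star of $x$ into the link of $f$. That link lies in the stars of both $f$ and $f'$, which are contractible. So on the star of $x$, both $\varphi$ and $\varphi'$ are homotopic to this extension relative to the link. Hence $\varphi\simeq\varphi'$.

Starting from the inclusion, shrink the vertices one at a time so that their images become disjoint and do not cover $Y$. The resulting map lands in a simplex. ∎

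Let $L_*$ be the oriented simplicial chain complex of $\Omega(X)$ with complex coefficients. It is a resolution of the trivial $G$-module. The self-embeddings of $D$ act on it by precomposition, through $G$-equivariant chain maps that preserve the augmentation.

### 2.2 Alternating classes

The following proposition is the main estimate of the paper.

**Proposition 2.3.** *For $p\ge1$ and all $q$, the operator $1-\nu$ is bijective on $\operatorname{Ext}^q_G(L_p,M)$.*

*Proof.* Identify $W=D\times[p+1]$ with a proper subset of $X$. The group in question is the sign-isotypic part of $H^q(G_{X\setminus W};M)$ for the subgroup $\Sigma_{p+1}\subset G_W$. Let $\chi\in\mathbb C[\Sigma_{p+1}]$ be the corresponding idempotent, and let $\tau\in\Sigma_{p+1}$ be a transposition. Fix one proper self-embedding $e$ of $W$ and a chain map $\tilde e$ as in (2).

For $t\ge1$ and $m=n^t$, the operator $\nu^t$ acts as $\frac1m(e_1+\dots+e_m)$, where the $e_j$ are self-embeddings of $W$ with disjoint images. By (E) we can write $e_j=g_je$ with $g_j\in G_W$. Let $\tau_j\in G_W$ be $e_j\tau e_j^{-1}$ on $e_j(W)$ and the identity elsewhere. These are commuting involutions, and
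$$\tau_je_j=e_j\tau,\qquad \tau_le_j=e_j\quad(l\ne j).$$
The elements
$$\chi_j=\frac{1-\tau_j}2\prod_{l\ne j}\frac{1+\tau_l}2$$
act on $M$ as mutually orthogonal projections. If $c$ is sign-isotypic, then $e_jc=\chi_je_jc$. Therefore
$$\nu^tc=\beta_t\,ec,\qquad\text{where}\quad\beta_t=\frac1m\sum_j\chi_jg_j\in\mathbb C[G_W].$$
By orthogonality, $\|\beta_tv\|^2=m^{-2}\sum_j\|\chi_jg_jv\|^2\le m^{-1}\|v\|^2$ for all $v\in M$.

Thus $\nu^t$ is induced by the chain map $\chi\beta_t\tilde e$ on the sign-isotypic subcomplex. Since $\tilde e$ does not depend on $t$, this chain map has norm less than $1$ in the degrees up to $q+1$ once $t$ is large. The Neumann series shows that $1-\nu^t$ is bijective on cohomology in degree $q$. Hence so is its factor $1-\nu$. ∎

*Proof of Theorem 2.1.* Let $Z$ be the kernel of the augmentation $L_0\to\mathbb C$. The modules $L_p$ with $p\geq1$ resolve $Z$. By Proposition 2.3 and the spectral sequence of this resolution, $1-\nu$ is bijective on $\operatorname{Ext}_G^*(Z,M)$. It is zero on $H^*(G;M)$. So the connecting maps in the long exact sequence vanish, and we get exact sequences
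$$0\to H^q(G;M)\to H^q(G_U;M)\to\operatorname{Ext}^q_G(Z,M)\to0 .$$

The augmentation and $1-\nu$ together define a $G$-map $L_0\to\mathbb C\oplus Z$ that commutes with $\nu$. By the exact sequence, it induces a bijection
$$H^q(G;M)\oplus\operatorname{Ext}^q_G(Z,M)\longrightarrow H^q(G_U;M).$$
By Lemma 1.5, this remains an isomorphism on the reduced groups, and $1-\nu$ remains invertible on the second summand. In both cases, then, restriction is split injective with image $\ker(1-\nu)$. Restricted classes are stable, and stable classes are fixed by $\nu$. ∎

## 3. The category of embeddings

Regard $N$ as a contravariant functor on $\mathbf{Emb}$ by means of the adjoints $e^*$, and let $H^*(\mathbf{Emb};N)$ denote its derived limits. Restriction to the automorphism group of $U$, followed by the inclusion $N(U)\subset M$, gives a map to $H^*(G_U;M)$. The goal of this section is the following comparison.

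**Theorem 3.1.** *The two maps*
$$\overline H^q(G;M)\longrightarrow\overline H^q(G_U;M)\longleftarrow\overline H^q(\mathbf{Emb};N)$$
*are injective and have the same image.*

Since $N(U)=P_DM$, the space $H^q(G_U;N(U))$ is a topological direct summand of $H^q(G_U;M)$. Define an operator on it by
$$\varepsilon=P_D\circ e,$$
where $e$ is a proper self-embedding of $D$. By (E), this does not depend on $e$.

**Lemma 3.2.** *The stable classes in $\overline H^q(G_U;M)$ are the classes in $\overline H^q(G_U;N(U))$ that are fixed by $\varepsilon$.*

*Proof.* For $W\subset D$, the group $G_W$ acts coordinatewise on harmonic cochains. So a reduced class is fixed by $G_W$ exactly when it is fixed by $P_W$. A stable class is therefore fixed by $P_D$ and by $\varepsilon$.

Conversely, let $c=P_Dec$. Then $c$ is fixed by $G_D$. We have $eP_D=P_{eD}e$ by (2), and $e^2c$ is fixed by $G_{D\setminus e^2D}$. The sets $eD$ and $D\setminus e^2D$ meet and cover $D$, so Lemma 1.2 gives
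$$ec=P_{eD}\,e^2c=P_{eD}P_{D\setminus e^2D}\,e^2c=P_D\,e^2c=\varepsilon c=c .$$
By (E), $c$ is stable. ∎

Call a covariant functor from $\mathbf{Emb}_+$ to vector spaces *null* if it sends all proper embeddings to zero.

**Lemma 3.3.** *The category $\mathbf{Emb}_+$ is contractible, and all derived limits of a null functor vanish.*

*Proof.* The natural embeddings $W\to W\sqcup C\leftarrow C$ give the first claim.

Let $J$ be the ideal of the linear category $R=\mathbb C[\mathbf{Emb}_+]$ spanned by the proper embeddings. A null functor is an $R/J$-module, so by change of rings it suffices to show that $(R/J)\otimes_R^{\mathbb L}\mathbb C=0$. At an object $W$, the complex $R\otimes^{\mathbb L}_R\mathbb C$ computes the homology of the poset of non-empty subobjects of $W$. The complex $J\otimes^{\mathbb L}_R\mathbb C$ computes that of the subposet of proper ones. The first poset has a greatest element. The second is the directed union of the proper parts of finite Boolean algebras, which are spheres of unbounded dimension. So both are contractible. ∎

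**Proposition 3.4.** *The operator $\varepsilon$ on $H^q(G_U;N(U))$ is idempotent, and restriction maps $H^q(\mathbf{Emb};N)$ bijectively onto its image.*

*Proof.* The projection $Q_\emptyset$ splits $N$ into a constant functor and a functor that vanishes at $\emptyset$. Each has the same cohomology over $\mathbf{Emb}$ as over $\mathbf{Emb}_+$. For the first, both categories are contractible. For the second, the standard cochain complexes coincide.

Let $\mathbf T$ be the category whose objects are the non-empty objects $Y\subsetneq X$, and whose morphisms $Y\to Y'$ are the $g\in G$ with $gY\subset Y'$. There are functors
$$\alpha\colon\mathbf T\to\mathbf{Emb}_+,\quad Y\mapsto Y,\qquad\qquad\beta\colon\mathbf T^{\mathrm{op}}\to\mathbf{Emb}_+,\quad Y\mapsto X\setminus Y,$$
which send $g$ to the restrictions of $g$ and of $g^{-1}$, respectively. Every non-empty object is isomorphic to a proper subset of $X$, so it suffices to consider comma categories under such subsets.

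By (E), the category $Y\downarrow\alpha$ is equivalent to the action category of $G_{X\setminus Y}$ on the poset $\{Y'\mid Y\subset Y'\subsetneq X\}$. This poset has a least element, so the comma category has the homology of $G_{X\setminus Y}$. By (A), we obtain
$$H^*(\mathbf{Emb}_+;N)\cong H^*(\mathbf T;\alpha^*N).$$

The category $W\downarrow\beta$ has the same description, and the least element of the poset is initial. The derived right Kan extensions of $\alpha^*N$ along $\beta$ are therefore the covariant functors
$$\Phi^q(W)=H^q(G_{X\setminus W};P_WM).$$
An inclusion $W\subset W'$ acts by restriction followed by $P_{W'}$. We get a spectral sequence
$$\lim\nolimits^p_{\mathbf{Emb}_+}\Phi^q\ \Longrightarrow\ H^{p+q}(\mathbf T;\alpha^*N),$$
whose edge map is restriction.

The group $G_W$ acts trivially on $\Phi^q(W)$. By (E), all proper embeddings $W\to W'$ thus induce the same map $\varepsilon_{W,W'}$, and $\varepsilon_{D,D}=\varepsilon$. The maps $\varepsilon_{W,W}$ form a natural idempotent of $\Phi^q$. Its image is isomorphic to a constant functor, and its kernel is null. By Lemma 3.3, the spectral sequence is concentrated in the column $p=0$, where it is $\varepsilon\,\Phi^q(D)$. ∎

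*Proof of Theorem 3.1.* Both restriction and $\varepsilon$ are induced by continuous chain maps. By Proposition 3.4 and Lemma 1.5, the map
$$(\mathrm{res},\,1-\varepsilon)\colon H^q(\mathbf{Emb};N)\oplus H^q(G_U;N(U))\to H^q(G_U;N(U))$$
is open. So restriction is a homeomorphism onto the topological summand cut out by $\varepsilon$. It therefore identifies $\overline H^q(\mathbf{Emb};N)$ with the fixed space of $\varepsilon$ in $\overline H^q(G_U;N(U))$. Now apply Lemma 3.2 and Theorem 2.1. ∎

## 4. The stable cohomology

We now compute $H^*(\mathbf{Emb};N)$, using that $N$ extends to $\mathbf{Par}$. In this section a *module* is a covariant functor from $\mathbf{Par}$ to complex vector spaces, and Ext is taken in modules.

### 4.1 Modules and their stalks

A module restricts to a contravariant functor on $\mathbf{Emb}$ along $e\mapsto e^{-1}$. This restriction has an exact left adjoint,
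$$(\operatorname{Ind}F)(Y)=\bigoplus_{W\subset Y}F(W),$$
where $W$ runs over the subobjects of $Y$. A partial embedding acts by restricting to its domain and then transporting. With $B=\operatorname{Ind}\mathbb C$, we thus have
$$H^*(\mathbf{Emb};N)=\operatorname{Ext}^*(B,N).$$

Let $\mathcal K(Y)$ be the space of closed subsets of $Y$, including the empty set. It is the inverse limit of the power sets of the finite clopen partitions of $Y$. Send the basis element $W$ of $B(Y)$ to the indicator function of $\{K\mid K\subset W\}$. By inclusion–exclusion, this identifies $B(Y)$ with the ring of locally constant functions on $\mathcal K(Y)$.

For any module $F$, the ring $B(Y)$ acts on $F(Y)$ through the partial identities. The *stalk* of $F$ at $K\in\mathcal K(Y)$ is the localization of $F(Y)$ at the corresponding maximal ideal. Exactness can be checked on stalks. The stalk of $\operatorname{Ind}F$ at $K$ is $\operatorname{colim}_{W\supset K}F(W)$.

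Let $I_k\subset B$ consist of the functions that vanish on all sets with fewer than $k$ points. This gives a filtration
$$B=I_0\supset I_1\supset I_2\supset\cdots.$$
The stalk of $I_k$ at $K$ is $\mathbb C$ if $|K|\ge k$, and is zero otherwise.

### 4.2 The graded pieces

Let $R_k\subset M_k$ be the linear span of the vectors $v-T_{i,a}v$ and $\sigma v-\operatorname{sgn}(\sigma)^dv$.

**Proposition 4.1.** *The subspace $R_k$ is closed. The group $\operatorname{Ext}^q(I_k/I_{k+1},N)$ is $M_k/R_k$ for $q=dk$, and is zero otherwise.*

*Proof.* Let $h=\mathbb C[\mathbf{Par}(Y_k,-)]$. This module is projective, and $\operatorname{Hom}(h,N)=M_k$. The $dk$ commuting elements $1-T_{i,a}$ act on $h$ by precomposition, and we form their Koszul complex $h\otimes\Lambda^*(\mathbb C^{[d]\times[k]})$. The group $\Sigma_k$ acts on it. The indicator function of the closed sets that meet every copy of $C$ lies in $I_k(Y_k)$, and defines a map $h\to I_k/I_{k+1}$. We claim that this makes the $\Sigma_k$-coinvariants of the Koszul complex a projective resolution of $I_k/I_{k+1}$.

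We check the claim on stalks. Inverting partial embeddings, we see that the stalk of $h$ at $K$ has as a basis the germs along $K$ of embeddings $\varphi$ of a neighbourhood of $K$ into $Y_k$. Let $K_a$ be the part of $\varphi(K)$ in the $a$-th copy of $C$. The operator $T_{i,a}$ acts as follows.

- If $K_a$ is empty, it multiplies $\varphi$ by $n$.
- If $K_a$ is non-empty and the $i$-th coordinates of all its points begin with the same letter, it composes $\varphi$ with the shift that deletes this letter.
- Otherwise it sends $\varphi$ to zero.

The stalk of the Koszul complex splits according to which $K_a$ are empty. If one of them is, then $1-T_{1,a}=1-n$ is invertible and the summand is exact. It remains to consider the germs that meet every copy. There are none if $|K|<k$.

Inverting the $T_{i,a}$ does not change the Koszul homology of the $1-T_{i,a}$. If $|K|>k$, then some $K_a$ contains two points. They differ in some coordinate $i$, so a power of $T_{i,a}$ kills $\varphi$. The localization is then zero.

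If $|K|=k$, the summand splits further according to the induced bijection $K\to[k]$. Any two germs at a point of embeddings into $C$ become equal after composing each with suitable shifts. Different composites of shifts take a given germ to different germs. So each of these pieces localizes to a free module of rank one over $\mathbb C[T_{i,a}^{\pm1}]$. Its Koszul homology is $\mathbb C$, in degree zero, and each germ represents $1$. The group $\Sigma_k$ permutes the pieces simply transitively. This proves the claim.

The Ext groups are therefore the $\Sigma_k$-invariants in the Koszul cohomology of the operators $1-T_{i,a}$ on $M_k$. By Lemma 1.4, only the summand $M_k^\circ$ contributes. There $\Theta_{i,a}=T_{i,a}^*/n$ has norm at most $n^{-1/2}$ and satisfies $\Theta_{i,a}T_{i,a}=1$. So
$$\lambda_{i,a}=(\Theta_{i,a}-1)^{-1}\Theta_{i,a}$$
is a left inverse of $1-T_{i,a}$, and it commutes with the operators that have other indices. Hence the $1-T_{i,a}$ form a regular sequence, and the cohomology is concentrated in degree $dk$.

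The product of the commuting idempotents $1-(1-T_{i,a})\lambda_{i,a}$ gives a $\Sigma_k$-invariant topological decomposition
$$M_k^\circ=\Big(\sum_{i,a}(1-T_{i,a})M_k^\circ\Big)\ \oplus\ \bigcap_{i,a}\ker T_{i,a}^* .\tag{3}$$
This shows that $R_k$ is closed. Finally, $\Sigma_k$ acts on the top exterior power by $\operatorname{sgn}^d$. ∎

### 4.3 Convergence of the filtration

The modules $I_k$ all have non-zero stalks at infinite closed sets. The next result shows that these sets contribute nothing.

**Proposition 4.2.** *We have $\operatorname{Ext}^q(I_k,N)=0$ for $q<k$.*

*Proof.* For a finite set $J$, let $B_J$ be induced from the functor that sends $W$ to the vector space with basis the continuous maps $W\to J$. The stalk of $B_J$ at $K$ has as a basis the continuous maps $K\to J$. For $J'\subset J$, define an idempotent endomorphism $\pi_{J'}$ of $B_J$ by restricting each $c\colon W\to J$ to $c^{-1}(J')$. On stalks, it projects onto the maps with values in $J'$. These idempotents give a decomposition
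$$B_J=\bigoplus_{J'\subset J}S_{J'},$$
where the stalk of $S_{J'}$ has as a basis the continuous surjections $K\to J'$. The module $S_{J'}$ depends only on $J'$, because the image of $\pi_{J'}$ is $B_{J'}$.

We first show that
$$\operatorname{Ext}^q(S_J,N)=0\quad\text{for }q<|J|.\tag{4}$$
The category of objects equipped with a continuous map to $J$ is equivalent to $\mathbf{Emb}^J$. By adjunction, $\operatorname{Ext}^*(B_J,N)$ is the cohomology of $\mathbf{Emb}^J$ with coefficients in $(W_j)_j\mapsto N(\bigsqcup_jW_j)$. Under this isomorphism, $\pi_{J'}$ acts by the projection onto $N(\bigsqcup_{j\in J'}W_j)$. This is immediate in degree zero, for any module in place of $N$, and it follows in all degrees because Ext is a universal $\delta$-functor. Hence $\operatorname{Ext}^*(S_J,N)=H^*(\mathbf{Emb}^J;F)$, where $F$ is the common kernel of the projections that omit one variable.

Let $\Theta=\frac1n\sum_bs_{1,b}^*$. By Lemma 1.4, the functor $F$ has the following property: whenever one variable is set equal to $C$, the operator $1-\Theta$ in that variable is bijective. We show by induction on $|J|$ that any functor with this property has no cohomology below degree $|J|$.

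Take cohomology in all the variables but one. By induction, the resulting contravariant functors $F^q$ on $\mathbf{Emb}$ vanish for $q<|J|-1$. Moreover $1-\Theta$ is bijective on $F^q(C)$. An element of $\lim F^q$ is determined by its component at $C$, since every object embeds in $C$, and this component is fixed by $\Theta$. So $\lim F^q=0$, and the spectral sequence for a product of categories completes the induction. This proves (4).

Now let $E_p\subset B_{[k]^{p+1}}$ be the sum of those $S_J$ for which $J\subset[k]^{p+1}$ surjects onto every factor. The coordinate projections make $E_*$ a complex augmented over $B$. Its stalk at $K$ is the standard complex of tuples of continuous surjections $K\to[k]$. Such surjections exist exactly when $|K|\ge k$, so $E_*$ is a resolution of $I_k$. Every $J$ that occurs has at least $k$ elements, and the proposition follows from (4). ∎

*Proof of the formula in Theorem 5.* Consider the extensions
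$$0\to I_k/I_{k+1}\to B/I_{k+1}\to B/I_k\to0 .$$
By induction and Proposition 4.1, $\operatorname{Ext}^q(B/I_k,N)=0$ for $q>d(k-1)$. The long exact sequence then shows that $\operatorname{Ext}^q(B/I_{k+1},N)$ agrees with $\operatorname{Ext}^q(B/I_k,N)$ for $q<dk$, and with $\operatorname{Ext}^q(I_k/I_{k+1},N)$ for $q\ge dk$. By Proposition 4.2, the map $\operatorname{Ext}^q(B/I_k,N)\to\operatorname{Ext}^q(B,N)$ is bijective for $k>q$.

Thus $H^q(\mathbf{Emb};N)$ is $M_k/R_k$ if $q=dk$, and is zero if $d$ does not divide $q$. All these bijections are induced by maps of modules, so they are homeomorphisms by Lemma 1.5. In particular $H^q(\mathbf{Emb};N)$ is Hausdorff, and Theorem 3.1 identifies it with $\overline H^q(G;M)$. ∎

## 5. Consequences

We determine the degrees in which a representation has cohomology, describe the 1-cocycles, and return to ordinary cohomology.

### 5.1 The cohomological representations

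**Theorem 5.1.** *There is an $\ell\in\{0,1,\dots,\infty\}$ such that, for $k\ge1$,*
$$\overline H^{dk}(G;M)\ne0\iff M_k^\circ\ne0\iff k\le\ell .$$
*We have $\ell\ge1$ if and only if some vector is fixed by a rigid stabilizer but not by $G$.*

We call $\ell$ the *length* of $M$.

*Proof.* By (3), $\overline H^{dk}(G;M)$ is the $\operatorname{sgn}^d$-isotypic part of $\bigcap\ker T_{i,a}^*\subset M_k^\circ$. Suppose that $0\neq v\in M_k^\circ$, and put
$$\psi^a_j=\Big(\prod_{i\in[d]}(s^a_{i,1}-s^a_{i,2})\Big)(s^a_{1,1})^j\,s^a_{1,2}\qquad(j\in[k]).$$
By Lemma 1.4, for fixed $a$ these operators on $M_k^\circ$ are injective, have mutually orthogonal ranges, and satisfy $T_{i,a}^*\psi_j^a=0$. So $\psi^1_1\psi_2^2\cdots\psi^k_kv$ is a non-zero vector in $\bigcap\ker T^*_{i,a}$ whose $\Sigma_k$-translates are mutually orthogonal. They span the regular representation, which contains $\operatorname{sgn}^d$. This proves the first equivalence.

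For $k\geq1$, embed $Y_{k+1}$ in $Y_k$ by putting the last two copies of $C$ into the last copy and fixing the others. This maps $M_{k+1}^\circ$ isometrically into $M_k^\circ$, which gives the existence of $\ell$. Finally, $M_1^\circ$ is the orthogonal complement of $M^G$ in $N(C)$, and every object embeds in $C$. ∎

The following definition is modelled on the representations of diffeomorphism groups studied by Vershik, Gelfand and Graev [VGG].

**Definition 5.2.** An *$\ell$-point representation* is a non-zero unitary representation of $G$ that admits an equivariant projection-valued measure $E$ on the space of $\ell$-element subsets of $X$, such that each $G_W$ acts trivially on the range of $E\{K\mid K\cap W=\emptyset\}$.

Recall that $G$ is a group of unitaries in the algebra of $r\times r$ matrices over $\mathcal O_n^{\otimes d}$, where the $s_{i,b}$ are the Cuntz generators of the $i$-th factor (see [Ne] for $d=1$). An element that takes the parametrizations $f_j$ of a partition to parametrizations $f'_j$ corresponds to $\sum_jf'_jf_j^*$.

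**Theorem 5.3.** *Let $1\le\ell<\infty$. Every $\ell$-point representation has length $\ell$, and every irreducible representation of length $\ell$ is an $\ell$-point representation. An irreducible representation has length one if and only if it extends to a representation of the $r\times r$ matrices over $\mathcal O_n^{\otimes d}$.*

*Proof.* Let $M$ be an $\ell$-point representation, and let $v$ be fixed by $G_W$. Integrating the counting measure of $K\cap W$ against $\langle E(\cdot)v,v\rangle$ gives a finite $G_W$-invariant measure on $W$. It is zero, because each proper subobject of $W$ has infinitely many disjoint translates. So for $Y\subsetneq X$, the space $N(Y)$ is exactly the range of $E\{K\subset Y\}$.

Viewing $Y_k$ as a proper subset of $X$, we find that $M_k^\circ$ corresponds to the set of those $K\subset Y_k$ that meet every copy of $C$. This set is empty for $k>\ell$. For $k=\ell$, its countably many translates cover the whole space. Hence the length is $\ell$.

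Conversely, let $M$ be irreducible of length $\ell$. The group $G$ and the ring $B(X)$ act on the Hilbert space $N(X)$. This gives an equivariant projection-valued measure $E$ on $\mathcal K(X)$ with $E\{K\subset Y\}=Q_Y$, and $G_W$ acts trivially on the range of $Q_{X\setminus W}$. Given a partition into boxes, the sets that meet exactly $k$ prescribed boxes correspond to a copy of $M_k^\circ$. So $E$ is supported on the sets with at most $\ell$ points. Likewise, each $N(Y)$ is spanned by the spaces $N(Y')$ with $Y'\subset Y$ of arbitrarily small measure.

For $Y\subsetneq X$, the space $N(Y)$ embeds isometrically both in $N(X)$ and in $M$, compatibly with inclusions and with $G$. Two objects of small measure do not cover $X$, so inner products between their subspaces are the same in $N(X)$ as in $M$. We obtain a non-zero equivariant isometry $N(X)\to M$, which is onto by irreducibility. Again by irreducibility, $E$ is supported on sets of a single cardinality. By the first part, that cardinality is $\ell$.

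If $\ell=1$, then $Y\mapsto Q_Y$ is additive. Hence $N(X)=N(C)^r$, and $\sum_bs_{i,b}s_{i,b}^*=1$ on $N(C)$. Together with Lemma 1.4, this gives the required extension. Conversely, an extension restricts on the diagonal subalgebra of continuous functions on $X$ to a projection-valued measure as in Definition 5.2, with $\ell=1$. ∎

**Example 5.4.** All lengths occur. The regular representation has length zero. The permutation representation on the $\ell$-element subsets of an orbit in $X$ has length $\ell$. The representation $\ell^2(\mathrm{Emb}^\circ(C,X))$ has infinite length. Indeed, if $f$ has image in $Y_k\subsetneq X$ and meets every copy of $C$, then the basis vector $\delta_f$ lies in $M_k^\circ$, because its orbit under the rigid stabilizer that defines $Q_a$ is infinite.

### 5.2 Cocycles

Let $d=1$, and let $\mathcal A\subset\mathrm{Emb}^\circ(C,X)$ be the set of parametrizations of proper cylinders. For every $g\in G$, the sets $g\mathcal A$ and $\mathcal A$ differ by finitely many elements. Farley's cocycle is $g\mapsto 1_{g\mathcal A}-1_{\mathcal A}\in\mathbb C[\mathrm{Emb}^\circ(C,X)]$. Its image under the equivariant map $v\in M_1=N(C)$ is
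$$c_v(g)=\sum_{f\in g\mathcal A\setminus\mathcal A}fv\ -\sum_{f\in\mathcal A\setminus g\mathcal A}fv .$$

**Theorem 5.5.** *The map $v\mapsto c_v$ induces an isomorphism $M_1/(1-T_1)M_1\cong\overline H^1(V_{n,r};M)$.*

*Proof.* We trace $v$ through the isomorphisms above. Up to a universal sign, its class in $\operatorname{Ext}^1(I_1/I_2,N)$ is the extension $\widetilde N$ obtained by adjoining to $N$ a generator $\xi\in\widetilde N(C)$ with $\xi-T_1\xi=v$. The empty set is an isolated point of $\mathcal K(Y)$, so $B=\mathbb C\oplus I_1$. The corresponding class in $\operatorname{Ext}^1(B,N)$ is the pullback along the projection $B\to I_1/I_2$.

Its restriction to $G_U$ is given by the affine action on the fibre of $\widetilde N(U)$ over the image of $1\in B(U)$. If the $f_j$ parametrize a partition of $U$ into cylinders, then $\xi_U=\sum_jf_j\xi$ lies in this fibre. Given $g\in G_U$, apply the relation
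$$f\xi=fv+\sum_bfs_{1,b}\,\xi$$
repeatedly to $g\xi_U$ and to $\xi_U$, until the terms involving $\xi$ agree. We find that $g\xi_U-\xi_U$ is given by the formula for $c_v(g)$, with $\mathcal A$ replaced by the parametrizations of the cylinders contained in the $f_j(C)$.

All but finitely many of the remaining elements of $\mathcal A$ have image in $D$, and those are fixed by $G_U$. So this cocycle differs from the restriction of $c_v$ by a coboundary. Theorem 3.1 finishes the proof. ∎

### 5.3 Ordinary cohomology

**Theorem 5.6.** *Let $M$ be a unitary representation of $G=dV_{n,r}$, and let $W\subsetneq X$ be a non-empty object. The following are equivalent:*

1. *$H^q(G;M)=0$ for all $q\ge0$.*
2. *$H^q(G;M)=0$ for $0\le q\le d+1$.*
3. *The group $G_W$ has no almost invariant unit vectors in $M$.*

*If $d\ge2$, then $H^q(G;M)=\overline H^q(G;M)$ for all $q$ and all $M$.*

*Proof.* We use the standard Laplacian criterion (see [BN, BS]): the operator $\Delta_q$ is invertible if and only if $H^q(G;M)=0$ and $H^{q+1}(G;M)$ is Hausdorff. A self-adjoint operator is invertible if and only if it is injective on the ultrapower. So $\Delta_q$ is invertible if and only if $\overline H^q(G;M_\omega)=0$, where $M_\omega$ is the ultrapower of $M$ along a non-principal ultrafilter on $\mathbb N$.

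Condition 3 says that $G_W$ fixes no non-zero vector of $M_\omega$. By (E), this means that the functor $N$ associated with $M_\omega$ vanishes. In that case all the $\Delta_q$ are invertible, by the formula in Theorem 5. So 3 implies 1, which implies 2.

If 2 holds, then $\Delta_0$ and $\Delta_d$ are invertible. So $M_\omega$ has no non-zero invariant vectors and has length zero. Theorem 5.1 gives 3.

Finally, $\Delta_q$ is invertible for every $M$ whenever $d$ does not divide $q$. If $d\ge2$, this applies to at least one of $q-1$ and $q$, and so $H^q(G;M)$ is Hausdorff. ∎
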